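# Strong convergence of the classical ensembles: the sharp coefficient dimension and the Tracy–Widom rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that independent $N\times N$ matrices from the classical Gaussian or Haar ensembles converge strongly with matrix coefficients of dimension $D_N$ if and only if $\log D_N=o(N^2)$. This answers a question of Pisier. The best previous range, $\log D_N=o(N)$, is the limit of the trace method. We also prove that the norm of every polynomial exceeds its free limit by a factor $1+\varepsilon$ with probability at most $CDNe^{-cN\varepsilon^{3/2}}$. This gives the predicted rate $N^{-2/3}$, up to a logarithm in general and with no loss at square-root edges.

## 1. Introduction

Let $M=(M_1,\dots,M_r)$ be independent $N\times N$ matrices from one of the six classical ensembles: GUE, GOE, GSE, or Haar measure on the unitary, orthogonal or compact symplectic group. Here $N$ is the complex size, so it is even in the symplectic cases. Let $x=(x_1,\dots,x_r)$ be the free limit, with trace $\tau$. In the Gaussian cases we write $M=G$, and $x=s$ is a free semicircular family. In the Haar cases we write $M=U$, and $x=u$ is a family of free Haar unitaries.

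Let $\mathcal P_{r,q}(D)$ be the space of polynomials
$$P=\sum_{|w|\le q}A_w\otimes w,\qquad A_w\in\mathbb M_D=M_D(\mathbb C).$$
The index $w$ runs over words in $r$ self-adjoint letters in the Gaussian cases, and over the free group in the Haar cases.

### Previous results

For fixed $P$, the strong convergence $\|P(M)\|\to\|P(x)\|$ is due to Haagerup and Thorbjørnsen [10], Schultz [19], and Collins and Male [6].

Pisier [17] asked how fast $D$ may grow with $N$. He obtained convergence for $D=o(N^{1/4})$, and an upper bound within a factor $2$ for linear polynomials when $D=e^{o(N)}$. The range of convergence was then extended to:

- $D=o(N/\log^3N)$, by Bandeira, Boedihardjo and van Handel [1];
- $D\le\exp(N^c)$, by Bordenave and Collins [3];
- $D\le\exp(N^{1/2-o(1)})$, by Magee and de la Salle [12];
- $D=\exp(o(N^{2/3}))$, by Parraud [15].

To my knowledge the best result is that of Chen, Garza-Vargas and van Handel [5]. For the Gaussian ensembles they prove
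$$\mathbb P\big[\|P(G)\|\ge(1+\varepsilon)\|P(s)\|\big]\le \frac{N}{c\varepsilon}e^{-cN\varepsilon^2}\qquad\text{when } D\le e^{cN\varepsilon^2},$$
with a logarithmic loss for the Haar ensembles. They leave two problems open [5, §1.3].

1. *The dimension.* Strong convergence holds for $D=e^{o(N)}$, and Pisier observed that it can fail for $D=e^{CN^2}$. What happens in between? Trace methods cannot decide this, because the expected number of outliers can already be large when $D=e^{CN}$.
2. *The rate.* The bound above gives the rate $(\log N/N)^{1/2}$. The expected rate is $N^{-2/3}$. The exponent $2/3$ was known in special cases, such as quadratic polynomials [9], but not for general $P$.

### New results

**Theorem A.** *Fix one of the six ensembles and a sequence of positive integers $D_N$. The following are equivalent.*

1. *$\log D_N=o(N^2)$.*
2. *For all $r,q$ and every deterministic sequence $P_N\in\mathcal P_{r,q}(D_N)$,*
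$$\|P_N(M)\|=(1+o(1))\|P_N(x)\|\quad\text{almost surely.}$$

*Moreover, in the Gaussian cases there are $C_0,C,c>0$, depending only on $r,q$, with the following property. If $0<\varepsilon\le\frac12$, $N\ge N_0(\varepsilon,r,q)$ and $\log D\le\varepsilon^{C_0/\varepsilon}N^2$, then every $P\in\mathcal P_{r,q}(D)$ satisfies*
$$\mathbb P\big[\|P(G)\|>(1+\varepsilon)\|P(s)\|\big]\le Ce^{-cN\varepsilon^2}.\tag{1.1}$$

**Theorem B.** *Fix one of the six ensembles. Let $P\in\mathcal P_{r,q}(D)$ be self-adjoint with $\|P(x)\|\le1$. Let $\mu$ be the spectral distribution of $P(x)$ and $\lambda$ the top of its spectrum. For $N^{-2/3}\le\varepsilon\le1$,*
$$\mathbb E\,\#\{\text{eigenvalues of }P(M)\text{ in }[\lambda+\varepsilon,\infty)\}\le CDN\,e^{-cN\varepsilon^{3/2}}\int\frac{\varepsilon^2\,d\mu(t)}{(\lambda+\varepsilon-t)^2},$$
*where $C,c>0$ depend only on $r,q$.*

The integral is at most $1$. Passing to the self-adjoint dilation of $P$, we get for every $P\in\mathcal P_{r,q}(D)$ and $0<\varepsilon\le 1$
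$$\mathbb P\big[\|P(M)\|>(1+\varepsilon)\|P(x)\|\big]\le CDN\,e^{-cN\varepsilon^{3/2}}.\tag{1.2}$$
For $D=N^{O(1)}$, the relative excess of the norm is therefore $O_{\mathbb P}((\log N/N)^{2/3})$.

If $P$ is fixed and $\mu([\lambda-t,\lambda])=O(t^{3/2})$, the integral is $O(\varepsilon^{3/2})$. In that case $\lambda_{\max}(P(M))\le\lambda+O_{\mathbb P}(N^{-2/3})$. The Tracy–Widom law for one GUE matrix shows that the exponent is optimal. We do not remove the logarithm at more singular edges.

Theorem A also has consequences for operator spaces. For a finite-dimensional operator space $V$, let $K_V(N,\Lambda)$ be the least $D$ for which some linear map $\psi:V\to\mathbb M_D$ satisfies
$$\|(\psi\otimes\mathrm{id})z\|\le\|z\|\le\Lambda\|(\psi\otimes\mathrm{id})z\|\qquad(z\in V\otimes\mathbb M_N).$$
For $\Lambda>1$ one always has $\log K_V(N,\Lambda)=O(N^2)$ [17]. Call an operator space *subquadratic* if, for some $\Lambda$, all its finite-dimensional subspaces satisfy $\log K_V(N,\Lambda)=o(N^2)$.

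**Corollary C.**

(a) *Every completely bounded map from a subquadratic space to the dual of another factors through the direct sum of a row and a column Hilbert space.*

(b) *Let $V=\ell_1^r$ with its maximal operator space structure, where $r\ge3$. If $1<\Lambda<r/(2\sqrt{r-1})$, then $\log K_V(N,\Lambda)\asymp N^2$.*

Part (a) is the operator space Grothendieck theorem, which Pisier [17] proved under the hypothesis $o(N)$.

### Method

We let the random matrices act by multiplication on conjugation-equivariant matrix-valued functions of $M$. On polynomials of degree $n\ll N$, these operators are within $O(n/N)$ in norm of an exact representation of the free limit. Theorem B follows by testing with a Chebyshev polynomial.

Theorem A requires degrees up to $o(N^2)$, where this approximation is false. We show that one operator $E$, a Casimir operator, controls the obstruction. The proof then has three parts.

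- If an outlier typically exists, a Gibbs state gives an equivariant function of degree $o(N^2)$ concentrated on the outliers.
- Outlying eigenvectors are almost orthogonal to $\mathbb C^D\otimes S$ for every small subspace $S\subset\mathbb C^N$. Representation theory shows that this makes the positive part of $E$ negligible on that function.
- Where the positive part of $E$ is negligible, equivariance and Parrott's completion theorem produce a representation of the free limit. This contradicts the existence of the outlier.

Creation and annihilation operators were used to prove concentration inequalities for Gaussian series in [2], where the block matrix in (2.3) is central. Related computations for matrices with fermionic and $q$-deformed entries appear in [20]. Our treatment of Haar matrices is in the spirit of the path-recording method [11]. Chebyshev polynomials are a classical tool at spectral edges; see [8]. Section 6 adapts the coupling of [6].

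## 2. Preliminaries

Constants $C,c>0$ depend only on $r,q$. The notation $o(1)$ refers to $N\to\infty$ with the small parameters fixed, uniformly in $D$ and in normalized $P$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm and $\operatorname{tr}$ for the normalized trace. Spectral projections are written $1(A>t)$. The projection onto $S\subset\mathbb C^N$ is $p_S$. Identity tensor factors are omitted.

### 2.1 Standard facts

**(F1)** The words $x_w$ are linearly independent in $L^2(\tau)$. Applying a dual basis gives $\|A_w\|\le C\|P(x)\|$.

**(F2)** The event $\mathcal B=\{\max_i\|M_i\|\le3\}$ has probability at least $1-Ce^{-cN}$, and each moment of $\|M_i\|$ is bounded in $N$. A function of $M$ that is $L$-Lipschitz for $\|\cdot\|_2$ deviates from its median by more than $t$ with probability at most $Ce^{-cNt^2/L^2}$.

For the groups, see [13, Theorem 5.17]. For $O(N)$ we always apply this fact conditionally on the determinants; this conditioning increases probabilities by at most $2^r$.

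Let $G_i^\circ$ be $G_i$ with its eigenvalues clipped to $[-3,3]$, and let $U_i^\circ=U_i$. The map $M\mapsto M^\circ$ is $1$-Lipschitz for $\|\cdot\|_2$, and $M^\circ=M$ on $\mathcal B$.

**(F3)** (Davis–Kahan.) For self-adjoint matrices $A,B$ and any $T$,
$$\|1(A\le t)\,T\,1(B\ge t+\delta)\|\le\|AT-TB\|/\delta.$$

Call a tuple $\hat x$ a *representation of $x$* if $x_i\mapsto\hat x_i$ extends to a unital $*$-representation of $C^*(x)$. Then $\|P(\hat x)\|\le\|P(x)\|$ and $\operatorname{sp}P(\hat x)\subset\operatorname{sp}P(x)$, for coefficients of any size.

**(F4)** Suppose $\sum_iL_iL_i^*\le1$ on a Hilbert space $H$. By the Frazho–Bunce–Popescu dilation theorem [18], there are isometries $S_i$ with orthogonal ranges on a larger space such that $S_i^*|_H=L_i^*$. In particular, $S_iy=L_iy$ whenever $\|L_iy\|=\|y\|$.

By universality of the Cuntz–Toeplitz algebra [7], the tuple $(S_i+S_i^*)$ is a representation of $s$. A unit vector killed by all $S_i^*$ induces the state $\tau$.

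### 2.2 The three symmetry classes

In the unitary case, let $K=U(N)$, let $\mathfrak p$ be the Hermitian matrices, and put $\kappa=0$ and $\sigma^2=1/N$.

In the orthogonal case put $B^\sharp=B^T$ and $\kappa=1$. In the symplectic case put $B^\sharp=JB^TJ^{-1}$ and $\kappa=-1$, where $J$ is block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. In both cases put
$$K=\{v\in U(N):v^\sharp=v^*\},\qquad\mathfrak p=\{B:B=B^*=B^\sharp\},\qquad\sigma^2=2/N.$$

Let $(Y_a)$ and $(Z_\nu)$ be Hilbert–Schmidt orthonormal bases of the real space $\mathfrak p$ and of the Lie algebra $\mathfrak k$ of $K$. Then $G_i=\sigma\sum_ag_{ia}Y_a$, with independent standard Gaussians $g_{ia}$. Computing in the standard bases gives
$$\sigma^2\sum_aY_a^2=1+\frac\kappa N,\qquad\sigma^2\sum_\nu Z_\nu\otimes Z_\nu=-\frac1N\sum_{j,k}e_{jk}\otimes(e_{kj}-\kappa^2e_{kj}^\sharp).\tag{2.1}$$
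Hence $\sigma^2\sum_\nu Z_\nu BZ_\nu=-\operatorname{tr}(B)1+\frac\kappa NB^\sharp$. Define
$$W(B)=-\sigma^2\sum_\nu Z_\nu[Z_\nu,B]=\Big(1-\frac\kappa N\Big)B-\operatorname{tr}(B)1+\frac\kappa NB^\sharp.$$
As a self-adjoint operator on $(\mathbb M_N,\|\cdot\|_2)$, it satisfies
$$W\le1+2/N.\tag{2.2}$$

We also have, for all vectors $z_a$,
$$\sum_b\Big\|\sum_aY_aY_bz_a\Big\|^2\le\sum_a\|z_a\|^2.\tag{2.3}$$
Indeed, the map $z\otimes B\mapsto\sum_{j,k}e_{jk}z\otimes e_{kj}B$ on $\mathbb C^N\otimes\mathbb M_N$ exchanges two tensor factors, so it is unitary. Its compression to $\mathbb C^N\otimes\mathfrak p_{\mathbb C}$ has $(b,a)$ block $Y_aY_b$.

### 2.3 Equivariant functions

Give $\mathbb M_N$-valued functions of $M$ the norm $\|f\|^2=\mathbb E\|f(M)\|_2^2$. Matrices act on these functions by left multiplication. Let $\mathcal H$ be the Hilbert space of *equivariant* functions:
$$f(vMv^*)=vf(M)v^*\qquad(v\in K).$$
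Let $\mathcal H_n\subset\mathcal H$ consist of the polynomials of degree at most $n$ in the entries and their conjugates. Let $\mathbf 1$ be the constant identity function, normalized to be a unit vector.

In the Gaussian cases write $\partial_{ia}=\partial/\partial g_{ia}$, with adjoint $\partial_{ia}^*=g_{ia}-\partial_{ia}$. Put
$$\mathcal N=\sum_{i,a}\partial_{ia}^*\partial_{ia},\qquad\ell_i=\sigma\sum_aY_a\partial_{ia}^*,\qquad E_{ij}=\sigma^2\sum_{a,b}Y_aY_b\,\partial_{jb}^*\partial_{ia},\qquad E=\sum_iE_{ii}.$$
The number operator $\mathcal N$ equals $n$ on the $n$th Wiener chaos. We have $G_i=\ell_i+\ell_i^*$, and $\ell_i$ is the part of $G_i$ that raises the chaos degree. Hence $\ell_i$ and $\ell_i^*$ preserve equivariance. The operator $E$ is self-adjoint on each chaos, and it preserves equivariance by (a) below.

**Lemma 2.1.**

(a) *$\ell_i^*\ell_j=(1+\kappa/N)\delta_{ij}+E_{ij}$. On polynomials of degree at most $n$, the block matrix $[E_{ij}]$ has norm at most $2n/N$.*

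(b) *On equivariant polynomials, $\sum_i\ell_i\ell_i^*=E+W$, where $W$ acts pointwise.*

(c) *The scalar polynomials of degree at most $n$ carry a unitary representation $\pi$ of $U(N)$, polynomial of degree at most $2n$, such that $NE=\sum_{j,k}e_{jk}\otimes d\pi(e_{kj})$.*

*Proof.* (a) The identity follows from $[\partial_{ia},\partial^*_{jb}]=\delta_{ij}\delta_{ab}$ and (2.1). Write $\nabla_iy=(\partial_{ia}y)_a$. By (2.3),
$$\Big|\sum_{i,j}\langle y_i,E_{ij}y_j\rangle\Big|\le\sigma^2\sum_{i,j}\|\nabla_jy_i\|\,\|\nabla_iy_j\|\le\sigma^2n\sum_i\|y_i\|^2.$$

(b) The second derivatives cancel by antisymmetry, so
$$\sum_i\ell_i\ell_i^*-E=\sigma^2\sum_{i,a,b}[Y_b,Y_a]\partial_{ib}^*\partial_{ia}=\sigma\sum_{i,a}[G_i,Y_a]\partial_{ia}.$$
Since $[G_i,Y_a]\in\mathfrak k$, it equals $-\sum_\nu Z_\nu\operatorname{Tr}([Z_\nu,G_i]Y_a)$. Differentiating the equivariance relation gives
$$\sigma^{-1}\sum_{i,a}\operatorname{Tr}([Z_\nu,G_i]Y_a)\,\partial_{ia}f=[Z_\nu,f].$$
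Substituting proves (b).

(c) Let $v\in U(N)$ act on $\mathfrak p_{\mathbb C}$ by $B\mapsto vB$ if $\kappa=0$, and by $B\mapsto vBv^\sharp$ otherwise. The derivative in the direction $Z$ has $(b,a)$ entry $N\sigma^2\operatorname{Tr}(ZY_aY_b)$. Identify the $m$th chaos with $\operatorname{Sym}^m(\mathfrak p_{\mathbb C}^{\oplus r})$. The induced representation satisfies
$$d\pi(Z)=N\sigma^2\sum_{i,a,b}\operatorname{Tr}(ZY_aY_b)\,\partial_{ib}^*\partial_{ia}.$$
Now use $\sum_{j,k}e_{jk}\operatorname{Tr}(e_{kj}B)=B$. ∎

## 3. The rate: proof of Theorem B

**Proposition 3.1.** *Let $1\le n\le cN$. On some Hilbert space containing $\mathcal H_n$ there are a representation $\hat x$ of $x$ and operators $\hat M_i$, self-adjoint in the Gaussian cases and unitary in the Haar cases, such that:*

1. *$\hat M_w\mathbf 1=M_w\mathbf 1$ for $|w|\le n$;*
2. *$\|\hat M_i-\hat x_i\|\le Cn/N$;*
3. *$\langle\mathbf 1,\hat x_w\mathbf 1\rangle=\tau(x_w)$ for all $w$.*

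*Proof in the Gaussian cases.* By Lemma 2.1(a), the row $\ell=[\ell_1\cdots\ell_r]:\mathcal H_{n-1}^r\to\mathcal H_n$ satisfies $\|\ell^*\ell-1\|\le2n/N$. Thus $L=\ell(\ell^*\ell)^{-1/2}$ is an isometry within $Cn/N$ of $\ell$, and its range is orthogonal to $\mathbf 1$.

Extend $L$ by zero to $\mathcal H_n^r$ and take the isometries $S_i$ from (F4). Let $\Delta_i$ equal $\ell_i-L_i$ on $\mathcal H_{n-1}$ and zero on its orthogonal complement. Put
$$\hat x_i=S_i+S_i^*,\qquad\hat M_i=\hat x_i+\Delta_i+\Delta_i^*.$$
Then $\hat M_i=G_i$ on $\mathcal H_{n-1}$, $\|\Delta_i\|\le Cn/N$, and $S_i^*\mathbf 1=0$. These give 1–3. ∎

For the Haar cases, let $j$ range over $\pm1,\dots,\pm r$, with a negative index denoting an inverse. The next lemma is a form of the amenability of the action of a free group on its compactified tree; compare [4, §5.2].

**Lemma 3.2.** *Let $\hat u_i$ be unitaries and $Q_j$ mutually orthogonal projections with $\hat u_jQ_{-j}\hat u_j^*=1-Q_j$. Then $\hat u$ is a representation of $u$.*

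*Proof.* To the directed edge $(v,vj)$ of the Cayley tree attach the projection $\hat u_vQ_j\hat u_v^*$. Opposite edges get complementary projections, and distinct edges leaving a vertex get orthogonal ones. The projections therefore decrease along non-backtracking paths, so they all commute.

A character of the algebra they generate orients the tree, with at most one edge leaving each vertex. Follow this orientation from $v$, staying put at a sink. Let $\mu_{v,w}$ be the fraction of the first $m$ positions that equal $w$. This defines positive operators satisfying
$$\sum_w\mu_{v,w}=1,\qquad\hat u_z\mu_{v,w}\hat u_z^*=\mu_{zv,zw},\qquad\sum_w|\mu_{e,w}-\mu_{j,w}|\le2/m.$$
Hence $V\xi=\sum_w\delta_w\otimes\mu_{e,w}^{1/2}\xi$ is an isometry with $\|V\hat u_j-(u_j\otimes\hat u_j)V\|\le\sqrt{2/m}$. Let $m\to\infty$ and apply Fell absorption to get $\|P(\hat u)\|\le\|P(u\otimes\hat u)\|=\|P(u)\|$. ∎

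*Proof of Proposition 3.1 in the Haar cases.* Let $\mathcal L^j_Z$ be differentiation along $U_j\mapsto e^{tZ}U_j$. Put
$$h_j=-\sigma^2\sum_\nu Z_\nu\mathcal L^j_{Z_\nu}.$$
This is a self-adjoint operator on each $\mathcal H_n$, and $h_j\mathbf 1=0$. We have two identities:
$$h_jU_j=U_j\Big(1-\frac\kappa N-h_{-j}\Big),\qquad\sum_jh_j=W\ \text{ on }\mathcal H_n.\tag{3.1}$$
The first follows from the product rule and the pointwise relation $\mathcal L^j_Z=-\mathcal L^{-j}_{U_j^*ZU_j}$. The second holds because $\sum_j\mathcal L^j_Zf=[Z,f]$ for equivariant $f$.

We claim that the spectrum of $h_j$ on $\mathcal H_n$ lies within $2n/N$ of $\{0,1\}$. Under translation of $U_j$, the scalar polynomials of degree at most $n$ are a sum of subrepresentations of tensor products of at most $n$ copies of $\mathbb C^N$ and its conjugate. On $\mathbb C^N$ tensored with such a product, $h_j$ is a sum of terms $\sigma^2\sum_\nu Z_\nu\otimes d\pi_t(Z_\nu)$, one for each factor $t$.

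Let $p_t$ project the first factor and factor $t$ onto their invariant maximally entangled vector, when there is one. By (2.1), each term is $p_t$, $-\mathrm{flip}/N$, or the sum of the two. For $t\ne t'$ we have $\|p_tp_{t'}\|=1/N$. The nonzero spectrum of $\sum_tp_t$ is that of the Gram matrix $[p_tp_{t'}]$ on $\bigoplus_t\operatorname{ran}p_t$, so it lies within $n/N$ of $1$. The flips contribute at most $n/N$ in norm. This proves the claim.

Let $Q_j=1(h_j>\frac12)$ on $\mathcal H_n$. By (2.2) and (3.1), $\sum_jQ_j\le1+Cn/N$. Also by (3.1), the space $\mathcal D_i=\{y\in\mathcal H_n:U_iy\in\mathcal H_n\}$ is invariant under $h_{-i}$, and $U_iQ_{-i}=(1-Q_i)U_i$ on it. Both $\mathcal D_i$ and $U_i\mathcal D_i$ contain $\mathcal H_{n-1}$.

For each $j$, add a copy of $\ell^2$ to $\mathcal H_n$ and include it in the range of $Q_j$. Then $Q_{-i}$ on $\mathcal D_i^\perp$ and $1-Q_i$ on $(U_i\mathcal D_i)^\perp$ both have infinite rank and corank. So $U_i|_{\mathcal D_i}$ extends to a unitary $\hat M_i$ with $\hat M_iQ_{-i}\hat M_i^*=1-Q_i$. This gives 1.

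For $j\ne j'$ we have $\|Q_jQ_{j'}\|=\|Q_j+Q_{j'}\|-1\le Cn/N$. The summation map on $\bigoplus_j\operatorname{ran}Q_j$ is therefore within $Cn/N$ of its polar part, which is an isometry. The images of the summands under this isometry define mutually orthogonal projections $Q_j'$, with $\|Q_j'-Q_j\|\le Cn/N$ and $Q_j'\mathbf 1=0$.

The projections $\hat M_iQ'_{-i}\hat M_i^*$ and $1-Q_i'$ are within $Cn/N$ of each other. Hence a unitary $z_i$ with $\|z_i-1\|\le Cn/N$ conjugates the first to the second. Put $\hat x_i=z_i\hat M_i$. Lemma 3.2 shows that $\hat x$ is a representation of $u$, and 2 holds. Finally, by induction on length, a nonempty reduced word beginning with $j$ sends $\mathbf 1$ into $\operatorname{ran}Q'_j$. This gives 3. ∎

*Proof of Theorem B.* We may assume that $N$ is large, since the integral is at least $\varepsilon^2/9$. Take $k=\lfloor c_1\varepsilon N\rfloor$ and apply Proposition 3.1 with $n=qk$. By (F1), if $c_1$ is small then $\hat X=P(\hat M)$ satisfies
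$$\|\hat X-P(\hat x)\|\le\varepsilon/2.$$
Let $\xi$ be the unit vector proportional to $1_D\otimes\mathbf 1$. For every real polynomial $h$ of degree at most $k$,
$$\mathbb E\operatorname{tr}h(P(M))^2=\|h(\hat X)\xi\|^2.$$

The map $y(t)=1+(t-\lambda-\varepsilon/2)/2$ sends $\operatorname{sp}\hat X$ into $[-1,1]$. With $T_k$ the Chebyshev polynomial, set
$$h(t)=\frac{T_k(y(t))-1}{y(t)-1},\qquad z=k\sqrt\varepsilon\ge cN\varepsilon^{3/2}\ge c.$$
For $|y|\le1$ we have $|h|\le\min(k^2,2/(1-y))$. Hence
$$|h(t)|\le\frac{z^2+4}{\lambda+\varepsilon-t}\qquad(t\in\operatorname{sp}\hat X).$$
For $t\ge\lambda+\varepsilon$, convexity of $T_k$ on $[1,\infty)$ gives
$$h(t)\ge\frac4\varepsilon\big(T_k(1+\varepsilon/4)-1\big)\ge\frac4\varepsilon\big(\cosh(z/2)-1\big).$$
Therefore
$$\mathbb E\operatorname{tr}1(P(M)\ge\lambda+\varepsilon)\le Ce^{-cz}\varepsilon^2\,\|(\lambda+\varepsilon-\hat X)^{-1}\xi\|^2.$$
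By the resolvent identity, the last norm is at most $2\|(\lambda+\varepsilon-P(\hat x))^{-1}\xi\|$. The spectral measure of $P(\hat x)$ at $\xi$ is $\mu$. Multiplying by $DN$ finishes the proof. ∎

## 4. Three tools for Theorem A

### 4.1 Outliers avoid small subspaces

The following statement holds for all six ensembles and places no restriction on $D$.

**Proposition 4.1.** *There is $C_1=C_1(r,q)$ with the following property. Fix $\varepsilon,\omega\in(0,\frac12]$. With probability $1-o(1)$,*
$$\|p_S\,1(P(M)\ge1+2\varepsilon)\|\le\omega$$
*simultaneously for all $D$, all self-adjoint $P\in\mathcal P_{r,q}(D)$ with $\|P(x)\|\le1$, and all subspaces $S\subset\mathbb C^N$ with $\dim S\le\omega^{C_1/\varepsilon}N$.*

*Proof.* View $\xi\in\mathbb C^D\otimes\mathbb C^N$ as a $D\times N$ matrix, so that $\langle\xi,(A\otimes B)\eta\rangle=\operatorname{Tr}(\xi^*A\eta B^T)$. We first show that, with probability $1-o(1)$, all such $P$ satisfy
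$$|\langle\xi,P(M)\xi\rangle|\le(1+\varepsilon)\|\xi\|_2^2\quad\text{whenever }\operatorname{rank}\xi\le\alpha N.\tag{4.1}$$
Here $\alpha=e^{-C'/\varepsilon}$ for a large constant $C'$.

*Balanced vectors.* Let $L=\lceil C/\varepsilon\rceil$. Call $\xi$ balanced if its nonzero singular values are within a factor $2^L$ of each other. A balanced unit vector of rank $m$ has $\|\xi\|_{\rm op}^2\le4^L/m$. Compressing the coefficients to the range of $\xi$ does not increase $\|P(x)\|$. So for these vectors we may take $D=m$.

For fixed $P\in\mathcal P_{r,q}(m)$ with $\|P(x)\|\le1$, put
$$\Phi_P(M)=\sup\big\{|\langle\xi,P(M^\circ)\xi\rangle|:\ \|\xi\|_2=1,\ \|\xi\|_{\rm op}^2\le4^L/m\big\}.$$
For unit $\xi$ we have $|\operatorname{Tr}(\xi^*A\xi B^T)|\le\|A\|\,\|\xi\|_{\rm op}\|B\|_2$. Thus $\Phi_P$ is $C2^Lm^{-1/2}$-Lipschitz. Since $m\le N$, (1.2) shows that its median is at most $1+\varepsilon/8$ for large $N$. By (F2),
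$$\mathbb P[\Phi_P>1+\varepsilon/4]\le C\exp(-c\varepsilon^24^{-L}mN).$$

The unit ball of $\mathcal P_{r,q}(m)$ has a $c\varepsilon$-net of size $(C/\varepsilon)^{Cm^2}$. If $C'$ is large, the union bound over these nets and over $m\le\alpha N$ is $o(1)$. Working on $\mathcal B$ and using (F1), we obtain (4.1) for balanced vectors, with $\varepsilon/2$ in place of $\varepsilon$.

*General vectors.* Write $\xi=\sum_j\xi_j$, where $\xi_j$ collects the singular values in $(2^{-j-1},2^{-j}]$. For $j<l$, on $\mathcal B$,
$$|\langle\xi_j,P(M)\xi_l\rangle|\le C\|\xi_j\|_1\|\xi_l\|_{\rm op}\le C2^{j-l}\|\xi_j\|_2^2,$$
where $\|\cdot\|_1$ is the trace norm. Cut $\mathbb Z$ into intervals of length $L$ with a uniformly random shift. The indices $j,l$ are separated with probability at most $(l-j)/L$. So for some shift, the terms joining different intervals total at most $C\|\xi\|_2^2/L\le\varepsilon\|\xi\|_2^2/2$. The sums over the intervals are mutually orthogonal balanced vectors. This proves (4.1).

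*Conclusion.* Let $d=\lceil C\varepsilon^{-1}\log(1/\omega)\rceil$, and let $S'$ be the span of the spaces $M_wS$ with $|w|\le qd$. If $C_1$ is large, then $\dim S'\le C^d\dim S\le\alpha N$. Since $P(M)^dp_S=(p_{S'}P(M)p_{S'})^dp_S$, (4.1) gives $\|P(M)^dp_S\|\le(1+\varepsilon)^d$. Hence
$$\|1(P(M)\ge1+2\varepsilon)\,p_S\|\le\Big(\frac{1+\varepsilon}{1+2\varepsilon}\Big)^d\le\omega.\qquad∎$$

### 4.2 Large Casimir eigenvalues are detected by small subspaces

**Lemma 4.2.** *Let $\pi$ be a finite-dimensional unitary polynomial representation of $U(N)$ of degree at most $d$. Put $\Omega=\sum_{j,l}e_{jl}\otimes d\pi(e_{lj})$. Let $t>0$, and let $k$ be a positive integer with $2d/t\le k<N$. Then every operator $R$ on $\mathbb C^D\otimes\mathbb C^N$ satisfies*
$$\|1(\Omega>t)\,(R\otimes1)\|^2\le\Big(1+\frac{2N}t\Big)\max_{\dim S=k}\|p_SR\|^2.$$

*Proof.* We may assume that $\pi$ is the irreducible representation $V_\lambda$, where $\lambda$ is a partition with $|\lambda|\le d$. By Pieri's rule, $\mathbb C^N\otimes V_\lambda=\bigoplus_jV_{\lambda+e_j}$, summed over those $j$ for which $\lambda+e_j$ is a partition. Let $\Pi_j$ be the corresponding projections.

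On $V_{\lambda+e_j}$, the operator $\Omega$ equals the content $\lambda_j+1-j$ of the added box. For $l\ge k$ we have $\lambda_l\le d/k\le t/2$. Thus $\Omega>t$ on $V_{\lambda+e_j}$ forces $\lambda_j>t$ and $j<k$.

Let $p=e_{11}+\dots+e_{kk}\in\mathfrak{gl}_N$. For a partition $\mu$, let $T_\mu\subset V_\mu$ be the top eigenspace of $p$, with eigenvalue $\mu_1+\dots+\mu_k$. It is the irreducible $U(k)\times U(N-k)$-module of highest weight $\mu$. Weyl's dimension formula gives
$$b(\mu):=\frac{\dim V_\mu}{\dim T_\mu}=\prod_{i\le k<l}\frac{\mu_i-\mu_l+l-i}{l-i}.$$
By Schur's lemma, the average of the $U(N)$-conjugates of the projection $p_{T_\mu}$ is $1/b(\mu)$.

The top eigenspace of $p$ in $\mathbb C^N\otimes V_\lambda$ is $\mathbb C^k\otimes T_\lambda=\bigoplus_{j\le k}T_{\lambda+e_j}$. Averaging its projection gives
$$\Gamma:=b(\lambda)\int_{U(N)}vpv^*\otimes\pi(v)p_{T_\lambda}\pi(v)^*\,dv=\sum_{j\le k}\frac{b(\lambda)}{b(\lambda+e_j)}\,\Pi_j.$$
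If $\lambda_j>t$, then
$$\frac{b(\lambda+e_j)}{b(\lambda)}=\prod_{l>k}\Big(1+\frac1{\lambda_j-\lambda_l+l-j}\Big)\le\prod_{i=1}^{N-k}\Big(1+\frac1{t/2+i}\Big)\le1+\frac{2N}t.$$
So $1(\Omega>t)\le(1+2N/t)\Gamma$. On the other hand, the integral formula gives
$$(R\otimes1)^*\,\Gamma\,(R\otimes1)\le\max_{\dim S=k}\|p_SR\|^2.\qquad∎$$

### 4.3 A one-sided criterion for the semicircular algebra

Lemma 4.2 controls only the positive part of $E$, so it does not yield the Cuntz relations. The next lemma shows that two inequalities suffice in their place.

**Lemma 4.3.** *Let $v_1,\dots,v_r$ and $\Theta\ge0$ act on a finite-dimensional Hilbert space $H$. Suppose that*
$$\sum_iv_iv_i^*\le1,\qquad\sum_i(v_i^*v_i-v_iv_i^*)\ge r-1-\Theta.$$
*Then there is a representation $\hat s$ of $s$ on a space containing $H$ such that*
$$\sum_i\|\hat s_iy-(v_i+v_i^*)y\|^2\le\langle y,\Theta y\rangle\qquad(y\in H).$$

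*Proof.* Let $v=[v_1\cdots v_r]$ and $H'=H^r$. Write $(1-v^*v)^{1/2}=[c_1\cdots c_r]$ with $c_i:H\to H'$. By hypothesis,
$$\sum_ic_i^*c_i=r-\sum_iv_i^*v_i\le(1-vv^*)+\Theta.$$
So there is a contraction $V:H\oplus H\to(H')^r$ with $V\big((1-vv^*)^{1/2}y,\Theta^{1/2}y\big)=(c_iy)_i$. Define $(b_iy)_i=V\big((1-vv^*)^{1/2}y,0\big)$. Then
$$\sum_ib_i^*b_i\le1-vv^*,\qquad\sum_i(c_i-b_i)^*(c_i-b_i)\le\Theta.$$

Consider the incomplete block matrix
$$\begin{pmatrix}[v_1\cdots v_r]&[-b_1^*\cdots-b_r^*]\\ [c_1\cdots c_r]&?\end{pmatrix}:H^r\oplus(H')^r\to H\oplus H'.$$
Its first column is an isometry and its first row is a contraction. Parrott's theorem [16] states that a $2\times2$ block matrix whose first row and first column are contractions can be completed to a contraction. Let $[d_1\cdots d_r]$ be such a completion, and put
$$L_i=\begin{pmatrix}v_i&-b_i^*\\c_i&d_i\end{pmatrix}.$$
Then $\sum_iL_iL_i^*\le1$, and each $L_i$ is isometric on $H$. By (F4), the representation $\hat s_i=S_i+S_i^*$ satisfies
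$$\hat s_iy=(L_i+L_i^*)y=\big((v_i+v_i^*)y,\ (c_i-b_i)y\big)\qquad(y\in H).\qquad∎$$

## 5. The Gaussian upper bound

We prove (1.1). After replacing $P$ by $P^*P$ and $q$ by $2q$, we may assume that $X=P(G)\ge0$ and $\|P(s)\|=1$. By (F2), it suffices to show that the median of $\|P(G^\circ)\|$ is at most $1+5\varepsilon$ for large $N$; rescaling $\varepsilon$ then gives (1.1).

Suppose that this fails. Then (F2) gives
$$\mathbb P[\|X\|\ge1+4\varepsilon]=1-o(1).\tag{5.1}$$

Let $c_0=c_0(r,q)$ be a small constant, chosen at the end. The constants $C$ below do not depend on it. Set
$$\theta=c_0\varepsilon^3,\qquad\zeta=\frac\theta\varepsilon,\qquad\beta=\frac{\log(DN^2)}\varepsilon,\qquad n=\Big\lceil\frac\beta{\theta^2}\Big\rceil,\qquad k=\Big\lceil\frac{8n}{\theta^4N}\Big\rceil.$$
If $C_0$ is large in terms of $c_0,r,q$, then $\log D\le\varepsilon^{C_0/\varepsilon}N^2$ implies, for large $N$,
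$$\beta\le N^2,\qquad\sqrt n\le\theta^4N,\qquad k\le\theta^{3C_1/\varepsilon}N.\tag{5.2}$$
This is the only use of the hypothesis on $D$.

### Step 1. A function of low degree concentrated on the outliers

Let
$$\rho=\frac{e^{\beta X}}{\operatorname{Tr}e^{\beta X}},\qquad f=\rho^{1/2}\in\mathbb M_D\otimes\mathcal H,\qquad F_w=G_wf\quad(|w|\le q).$$
Then $\|f(G)\|_2=1$ for every $G$. On the event in (5.1),
$$\|1(X<1+3\varepsilon)f\|_2^2\le DNe^{-\beta\varepsilon}=1/N.\tag{5.3}$$
We claim that
$$\|1(\mathcal N>n)F_w\|\le C\theta.\tag{5.4}$$

For $\partial=\partial_{ia}$, we have the following form of the Stroock–Varopoulos inequality:
$$4\|\partial f\|_2^2\le\operatorname{Tr}(\partial\rho\,\partial\log\rho)=\beta\operatorname{Tr}(\partial\rho\,\partial X).\tag{5.5}$$
In an eigenbasis of $\rho$, the inequality reduces to
$$\frac4{(\sqrt a+\sqrt b)^2}\le\frac{\log a-\log b}{a-b},$$
which compares the logarithmic and arithmetic means of $\sqrt a,\sqrt b$. The equality in (5.5) uses $\operatorname{Tr}\partial\rho=0$.

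Since $\|\partial\rho\|_1\le2\|\partial f\|_2$, (5.5) also gives the crude bound $\|\partial f\|_2\le\beta\|\partial X\|$. We may therefore sum (5.5) and integrate by parts:
$$4\sum_{i,a}\|\partial_{ia}f\|^2\le\beta\,\mathbb E\operatorname{Tr}(\rho\,\mathcal NX)\le\beta\,\mathbb E\|\mathcal NX\|\le C\beta.$$
For the last step, note that $\mathcal NG_w$ is $|w|G_w$ minus at most $q^2$ terms of the form $\sigma^2\sum_aG_{w_1}Y_aG_{w_2}Y_aG_{w_3}$. By (2.1), the completely positive map $B\mapsto\sigma^2\sum_aY_aBY_a$ has norm at most $2$.

Now apply the product rule to $F_w=G_wf$. The terms $(\partial G_w)f$ contribute at most $C$ to $\sum_{i,a}\|\partial_{ia}F_w\|^2$, by the same completely positive bound. The terms $G_w\partial f$ contribute at most $C\beta$ on $\mathcal B$. Off $\mathcal B$ they contribute $o(1)$, by the crude bound, $\beta\le N^2$ and (F2). Thus $\|\mathcal N^{1/2}F_w\|^2\le C\beta$, which gives (5.4).

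### Step 2. The positive part of $E$ is negligible

Let $\Pi=1(\mathcal N\le n)\,1(E\le\theta^2)$. We claim that
$$\|(1-\Pi)F_w\|\le C\zeta\qquad(|w|\le q).\tag{5.6}$$

Lemma 4.2 does not apply directly, because the outlier projection depends on the variables that $E$ differentiates. We separate these two roles. Let $G',G''$ be independent copies of $G$ and realize
$$G=\sqrt{1-\theta^2}\,G'+\theta G''.$$
Let $\iota$ be the isometry that regards a function of $G$ as a function of $(G',G'')$. Double primes mark operators acting in $G''$ only.

The coordinates satisfy $g''=\theta g+\sqrt{1-\theta^2}\,\tilde g$, where $\tilde g$ is standard Gaussian and independent of $g$. Hence
$$\partial''\iota=\theta\,\iota\partial,\qquad\partial''^*\iota=\theta\,\iota\partial^*+\sqrt{1-\theta^2}\,\tilde g\,\iota.$$
For a polynomial $y$, it follows that
$$(E''\iota-\theta^2\iota E)y=\theta\sqrt{1-\theta^2}\,\sum_{i,b}\tilde g_{ib}\;\iota\Big(\sigma^2\sum_aY_aY_b\,\partial_{ia}y\Big).$$
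The summands are orthogonal. By (2.3), on polynomials of degree at most $n$,
$$\|E''\iota-\theta^2\iota E\|\le\frac{2\theta\sqrt n}N.$$
The error has order $\sqrt n/N$ instead of $n/N$. This is what permits degrees of order $N^2$.

By (F3) and (5.2), on the same space,
$$\|1(E''\le\theta^4/2)\,\iota\,1(E>\theta^2)\|\le\frac{4\sqrt n}{\theta^3N}\le4\theta.$$
Put $Q=1(\mathcal N''\le n)\,1(E''>\theta^4/2)$. For $y$ of degree at most $n$, write $y=\iota^*Q\iota y+\iota^*(1-Q)\iota y$. This gives $\|1(E>\theta^2)y\|\le\|Q\iota y\|+4\theta\|y\|$. Together with (5.4), we obtain
$$\|(1-\Pi)F_w\|\le\|Q\iota F_w\|+C\theta.\tag{5.7}$$

Define $R(G')=G'_w\,1(P(G')\ge1+2\varepsilon)$ if $G'$ lies in $\mathcal B$ and in the event of Proposition 4.1 with $\omega=\theta^3$. Otherwise put $R(G')=0$.

When $G,G',G''$ all lie in $\mathcal B$, we have $\|G_w-G_w'\|\le C\theta$ and $\|P(G)-P(G')\|\le C\theta$. Then (F3) gives
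$$\|1(P(G')<1+2\varepsilon)\,1(P(G)\ge1+3\varepsilon)\|\le C\theta/\varepsilon.$$
The exceptional events contribute $o(1)$ in $L^2$, since $\|f(G)\|_2=1$ pointwise. Using (5.3), we conclude that
$$\|\iota F_w-R(G')\,\iota f\|\le C\zeta+o(1).\tag{5.8}$$

Now fix $G'$. For $\dim S=k$ we have $p_SG'_w=p_SG_w'p_{S'}$, where $S'=(G_w')^*S$. Proposition 4.1 and (5.2) therefore give $\|p_SR(G')\|\le3^q\theta^3$.

By Lemma 2.1(c), we may apply Lemma 4.2 to $\Omega=NE''$, with $d=2n$ and $t=\theta^4N/2$. The column indices of our matrix-valued functions only add multiplicity. As an operator on functions of $G''$,
$$\|QR(G')\|^2\le(1+4\theta^{-4})\,9^q\theta^6\le C\theta^2.$$
Integrating over $G'$ gives $\|QR(G')\iota f\|\le C\theta$. With (5.7) and (5.8), this proves (5.6).

### Step 3. A representation of the free limit

Let $H=\Pi\mathcal H$, a finite-dimensional space. By Lemma 2.1(a),(b) and (2.2), for large $N$ and $y\in H$,
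$$\sum_i\|\ell_i^*y\|^2\le(1+2\theta^2)\|y\|^2,\qquad\sum_i\|\ell_iy\|^2\le C\|y\|^2.\tag{5.9}$$
In particular, $G_i\Pi$ and $\Pi G_i$ have norm at most $C$ on $\mathcal H$. The operators
$$v_i=(1+2\theta^2)^{-1/2}\,\Pi\ell_i|_H$$
satisfy $\sum_iv_iv_i^*\le1$.

We check the second hypothesis of Lemma 4.3. Since $G_i$ is unbounded, we use the cutoff $\varphi=\min\{1,(4-\max_i\|G_i\|)_+\}$. It is $\sigma$-Lipschitz in $g$. Its commutators with $\ell_i$ and $\ell_i^*$ are $\mp\sigma\sum_aY_a\partial_{ia}\varphi$, which have norm at most $\sigma^2$.

On equivariant polynomials, $E$ cancels between parts (a) and (b) of Lemma 2.1:
$$\sum_i(\ell_i^*\ell_i-\ell_i\ell_i^*)=r(1+\kappa/N)-W.$$
The right side acts pointwise and is at least $r-1-C/N$. Apply the identity to $y\in H$, pair with $\varphi y$, and use (5.9) and the commutator bound. This gives
$$\sum_i\operatorname{Re}\langle\varphi G_iy,(\ell_i-\ell_i^*)y\rangle\ge(r-1)\langle\varphi y,y\rangle-\frac CN\|y\|^2.$$
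On the other hand,
$$\|\Pi\ell_iy\|^2-\|\Pi\ell_i^*y\|^2=\operatorname{Re}\langle\Pi G_iy,(\ell_i-\ell_i^*)y\rangle.$$

Define $T\ge0$ on $H$ by
$$\|Ty\|^2=\|(1-\varphi)y\|^2+\sum_i\|(\varphi-\Pi)G_iy\|^2.$$
The two preceding formulas and (5.9) yield
$$\sum_i\big(\|v_iy\|^2-\|v_i^*y\|^2\big)\ge(r-1-C\theta^2)\|y\|^2-C\|y\|\,\|Ty\|.$$
So Lemma 4.3 applies with $\Theta=C(\zeta+T^2/\zeta)$. Let $\hat s$ be the resulting representation. The conclusion of the lemma is an operator inequality, so it also holds on $\mathbb M_D\otimes H$.

Put $y_w=\Pi F_w$ and let $|w|<q$. We know that $\|y_w-F_w\|\le C\zeta$ by (5.6). The operators $\varphi G_i$ and $\Pi G_i$ have norm at most $C$. Also $\|(1-\varphi)F_{w'}\|=o(1)$ for $|w'|\le q$. Therefore
$$(1-\varphi)y_w=O(\zeta),\qquad\varphi G_iy_w=y_{iw}+O(\zeta),\qquad\Pi G_iy_w=y_{iw}+O(\zeta).$$
It follows that $\|Ty_w\|\le C\zeta$ and $\langle y_w,\Theta y_w\rangle\le C\zeta$. Lemma 4.3 now gives $\|\hat s_iy_w-y_{iw}\|\le C\sqrt\zeta$.

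By induction on $|w|$, we get $\|\hat s_wy_\emptyset-F_w\|\le C\sqrt\zeta$ for all $|w|\le q$. Summing against the coefficients of $P$,
$$\|Xf\|\le\|P(\hat s)y_\emptyset\|+C\sqrt\zeta\le1+C\sqrt{c_0}\,\varepsilon.$$
But (5.1) and (5.3) give $\|Xf\|\ge1+3\varepsilon-o(1)$. For small $c_0$ this is a contradiction, and (1.1) is proved. ∎

## 6. Completion of the proofs

### 6.1 The upper bound in Theorem A

Assume $\log D_N=o(N^2)$. In the Gaussian cases, (1.1) and the Borel–Cantelli lemma give the upper bound.

In the Haar cases, (F2) shows that it suffices to prove the upper bound in probability. We may assume that $P=P_N$ has the form $P_0^*P_0$, with $\|P(u)\|=1$.

The law of $\mathrm i[s_1,s_2]$ is symmetric and has no atoms [14]. So some odd continuous function $\psi:\mathbb R\to[-\pi,\pi]$ maps it to the uniform law. Take $2r$ Gaussian matrices of the matching symmetry class and set
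$$U_j'=\exp\big(\mathrm i\,\psi(\mathrm i[G_{2j-1},G_{2j}])\big).$$
Since $\psi$ is odd, the exponent lies in $\mathfrak k$. Thus the $U'_j$ are independent elements of $K$ with conjugation-invariant laws.

The same formula applied to $s$ gives free Haar unitaries. Approximate $e^{\mathrm i\psi}$ uniformly by polynomials on $[-18,18]$. Then (F1) and the Gaussian case give $\|P(U')\|\le1+o(1)$ in probability.

Every element of $K$ is conjugate in $K$ to a normal form with ordered eigenangles. This form is diagonal in the unitary and symplectic cases. In the orthogonal case it consists of plane rotations followed by at most two entries $\pm1$.

Put $U_j$ and $U_j'$ in normal form and conjugate both by the same independent Haar element, independently for each $j$. This preserves the laws of $U$ and $U'$. Both spectra equidistribute on the circle, so under this coupling $\|U_j-U_j'\|_2^2=o(N)$ in probability.

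Fix $\varepsilon,\omega\in(0,\frac12]$. Let $S$ be spanned by the right singular vectors of the matrices $U_w-U_w'$, $|w|\le q$, whose singular values exceed $\omega$. Then $\dim S=o(N)$ in probability.

Suppose that $\|P(U)\|\ge1+2\varepsilon$, and let $\xi$ be a top unit eigenvector. Outside an event of probability $o(1)$, Proposition 4.1 gives $\|p_S\xi\|\le\omega$. Hence $\|(U_w-U_w')\xi\|\le3\omega$, and
$$\|P(U)\|=\|P(U)\xi\|\le\|P(U')\|+C\omega.$$
Choosing $C\omega<\varepsilon$ shows that $\mathbb P[\|P(U)\|\ge1+2\varepsilon]\to0$.

### 6.2 The lower bound

The lower bound holds for arbitrary $D_N$ and is known; see [5, §9.1] and [12]. We recall the argument.

The algebra $C^*(x)$ is exact. So for each $\varepsilon>0$, the span of the words of length at most $q$ embeds $(1+\varepsilon)$-completely isomorphically in some $\mathbb M_d$. Vectors in $\mathbb C^D\otimes\mathbb C^d$ have rank at most $d$. Hence for each $P$ there are contractions $V,V':\mathbb C^d\to\mathbb C^D$ such that $P'=V^*PV'$ satisfies $\|P'(x)\|\ge\|P(x)\|/(1+\varepsilon)$. Clearly $\|P(M)\|\ge\|P'(M)\|$.

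Asymptotic freeness and faithfulness of $\tau$ give $\liminf\|P'(M)\|\ge\|P'(x)\|$ almost surely, for fixed $P'$. By compactness this is uniform on the unit ball of $\mathcal P_{r,q}(d)$. Letting $\varepsilon\to0$ completes the proof that 1 implies 2.

### 6.3 Necessity

We apply Pisier's net argument [5, Appendix A] to a corner of the matrices. Suppose that $\log D_N\ge\delta N^2$ along a subsequence. Take $r$ large, and put $\alpha=2500/r\le1/10$ and $m=2\lfloor\alpha N/2\rfloor$.

Let $B_i$ be the upper left $m\times m$ corner of $M_i$. With probability tending to one,
$$\|B_i\|\le3\sqrt\alpha,\qquad\operatorname{tr}B_i^*B_i\ge\alpha/2.$$
In the Gaussian cases, $B_i$ is a rescaled matrix from the same ensemble. In the Haar cases, write the first $m$ columns as $Z(Z^*Z)^{-1/2}$, where $Z$ is Gaussian with singular values in $[1-\sqrt\alpha-o(1),1+\sqrt\alpha+o(1)]$. The top square block of $Z$ has norm $2\sqrt\alpha+o(1)$, and its mean square singular value is $\alpha+o(1)$. Both bounds follow.

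Choose a $\frac1{36}$-net of size at most $e^{9m^2}$ in the unit ball of $\mathbb M_m$. Let $A_1,\dots,A_r$ be block diagonal, with blocks running through all $r$-tuples from the net. Their dimension is at most $me^{9rm^2}=e^{O(N^2/r)}$. For large $r$ this is less than $D_N$ along the subsequence, and we pad with zeros.

Some block tuple is within $\frac1{36}$ of $(\bar B_i/(3\sqrt\alpha))_i$. Testing that block on $m^{-1/2}\sum_{j\le m}e_j\otimes e_j$ gives
$$\Big\|\sum_iA_i\otimes M_i\Big\|\ge r\Big(\frac{\sqrt\alpha}6-\frac{\sqrt\alpha}{12}\Big)>4\sqrt r.$$
The free Khintchine inequality gives $\|\sum_iA_i\otimes x_i\|\le2\sqrt r$. So statement 2 fails, and Theorem A is proved. ∎

### 6.4 Proof of Corollary C

(a) Let $a_1,\dots,a_r$ span $V$, and let $\psi$ attain $K_V(N,\Lambda)$. Put
$$\|a\|_{RC}^2=\max\Big(\Big\|\sum_j a_j^*a_j\Big\|,\Big\|\sum_j a_ja_j^*\Big\|\Big).$$
For $N\ge r$ we have $\|\psi(a)\|_{RC}\le\|a\|_{RC}$. Let $Z_j=(G_{2j-1}+\mathrm iG_{2j})/\sqrt2$ be Ginibre matrices. Theorem A, uniform integrability and the free Khintchine inequality give
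$$\limsup_N\mathbb E\Big\|\sum_ja_j\otimes Z_j\Big\|\le\Lambda\limsup_N\mathbb E\Big\|\sum_j\psi(a_j)\otimes Z_j\Big\|\le2\Lambda\|a\|_{RC}.$$
The same bound holds at every matrix level, because $K_{M_d(V)}(N,\Lambda)\le dK_V(dN,\Lambda)$. This property is called complete tightness in [17], where it is shown to imply the factorization.

(b) The upper bound holds for every $V$. For the lower bound, note that $\|\sum_je_j\otimes U_j\|=r$ for any unitary matrices $U_j$, as one sees by mapping $e_j$ to $\bar U_j$.

The matrices $\psi(e_j)$ are contractions. By convexity, Fell absorption and the Akemann–Ostrand formula,
$$\Big\|\sum_j\psi(e_j)\otimes u_j\Big\|\le\Big\|\sum_ju_j\Big\|=2\sqrt{r-1}.$$
If $\log K_V(N,\Lambda)=o(N^2)$ along a subsequence, Theorem A gives $r\le2\Lambda\sqrt{r-1}$. This contradicts the choice of $\Lambda$. ∎
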